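\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\title{The zero-dispersion limit of the Hunter--Saxton equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the limit $\e\to0$ of $(u_t+uu_x+\e u_{xxx})_x=\frac12u_x^2$ beyond wave breaking, a problem raised by Hunter and Zheng in 1995. For all data of finite energy, every limit solves the Hunter--Saxton equation coupled to a Vlasov equation for short waves. We deduce that the limit is the conservative solution for all piecewise convex data, multipeakons included, and for a dense $G_\delta$ set of finite-energy data. For another dense set of data, a subsequence converges to a function that does not solve the Hunter--Saxton equation. For piecewise analytic data, approximated arbitrarily in the energy norm, we find the exact time up to which the conservative solution is selected.
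\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

This paper concerns the behavior, as $\e\downarrow0$, of solutions to the Cauchy problem
\begin{equation}\label{eq:dHS}
u_t+uu_x+\e u_{xxx}=\frac14\int_{-\infty}^xu_x^2\,dz-\frac14\int_x^\infty u_x^2\,dz,\qquad u|_{t=0}=u_0.
\end{equation}
For $\e=0$ this is the Hunter--Saxton (HS) equation, derived in \cite{HS} for orientation waves in a nematic liquid crystal. For $\e>0$ smooth data have global smooth solutions \cite{AA}. For $\e=0$, the slope tends to $-\infty$ in finite time unless $u_0$ is nondecreasing.

At such a wave breaking, the energy density $u_x^2\,dx$ may concentrate, and weak solutions differ in what happens to the concentrated energy. Conservative solutions keep it, so that the energy measure obeys $\mu_t+(u\mu)_x=0$, see \cite{HZ1,BHR,GH,GLW}. Dissipative solutions discard it \cite{BC,Da}, and $\alpha$-dissipative solutions discard a prescribed fraction \cite{GN}. Christiansen and Grunert \cite{CG,CG2} have shown how to compute $\alpha$-dissipative solutions, and uniqueness for constant $\alpha$ is proved in \cite{GL}. In all of these works the rule of continuation is imposed. One would like to know which continuation emerges when a small regularizing term is added and then removed.

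Hunter and Zheng \cite{HZ2} posed this question for viscosity and for dispersion. For the simplest datum that breaks, they proved that vanishing viscosity selects a unique weak solution. This is the dissipative one, see also \cite{LZ}. For vanishing dispersion they gave numerical evidence that a different weak solution is selected. Since \eqref{eq:dHS} conserves energy, the expected limit is the conservative solution. To our knowledge this has been neither proved nor disproved for any datum that breaks. For the Korteweg--de Vries (KdV) equation, the zero-dispersion limit ceases to solve the dispersionless equation after breaking \cite{LL}.

We show that the expectation is correct for large classes of data and false in general. For data of finite energy, every limit solves
\begin{subequations}\label{eq:system}
\begin{align}
u_t+uu_x&=f, & f&=\tfrac12\mu(t,(-\infty,x))-\tfrac14\mu(t,\R),\label{eq:sysu}\\
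\mu_t+(u\mu-2P)_x&=0, & P&=\textstyle\int(u-q)^{3/2}n\,dq,\label{eq:sysmu}\\
n_t+((2q-u)n)_x+(fn)_q&=0, & q&<u(t,x),\label{eq:sysn}
\end{align}
\end{subequations}
in the sense of Theorem~\ref{thm:limit} and Lemma~\ref{lem:rays}. Here $n$ is the density of wave action of oscillations with wavenumber $\sqrt{2(u-q)/(3\e)}$. Equation \eqref{eq:sysn} is the law of conservation of wave action \cite{BG}, in a mean flow that is merely H\"older continuous. From \eqref{eq:system} we obtain four results.
\begin{enumerate}[label=(\alph*)]
\item A limit that solves the HS equation is conservative (Corollary~\ref{cor:only}). No other $\alpha$-dissipative solution can arise.
\item The limit exists and is conservative for all times if $u_0$ is piecewise convex, in particular if it is piecewise linear (Theorem~\ref{thm:conv}). The same holds for a dense $G_\delta$ set of finite-energy data (Corollary~\ref{cor:generic}).
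\item Let $u_0$ be piecewise analytic. Convergence to the conservative solution on $[0,T]$ holds for all data tending to $u_0$ in the energy norm if and only if
\begin{equation}\label{eq:Tstar}
T\le T_*:=\inf\Big\{-\frac{2}{u_0'(x)}:\ u_0'(x)<0\ \text{and}\ u_0''(x)<0\Big\}
\end{equation}
(Theorem~\ref{thm:threshold}).
\item For a dense set of finite-energy data, held fixed as $\e\to0$, a subsequence converges to a function that does not solve the HS equation (Theorem~\ref{thm:fixed}).
\end{enumerate}
The data in (d) have a cusp. We do not settle what happens after $T_*$ for a smooth datum that is held fixed, nor whether \eqref{eq:system} has a natural uniqueness class.

Convexity enters because short waves travel to the left relative to the flow and gain energy where $u_x<0$. On a convex piece of the profile, wave breaking advances to the right, so the waves move away from the region that is about to break. On a concave piece it advances to the left. A wave packet can then stay just ahead of the singularity and be amplified by an arbitrarily large factor.

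There are two main difficulties. The first is to derive \eqref{eq:sysn} from a bound on $u_x$ in $L^2$ alone, since the energy exchange between scales is cubic in $u_x$. We pair $u_x$ with the derivative of the diagonal Green's function of the KdV Lax operator, an object whose use at low regularity we take from Killip and Vi\c{s}an \cite{KV}. In the balance law \eqref{eq:balance} for this pairing, the cubic terms integrate to zero. The second difficulty is that \eqref{eq:sysn} holds only for $q<u$, so waves may be created at the boundary $q=u$. We control this by a one-sided bound on $u_x$ between characteristics, and by an ordering principle for the trajectories of \eqref{eq:sysn}.

Section~\ref{sec:background} recalls conservative solutions and the theory of \eqref{eq:dHS}. Section~\ref{sec:limit} derives the limit system and its basic properties. Convergence is proved in Section~\ref{sec:conv}, and its failure in Section~\ref{sec:fail}. In Section~\ref{sec:examples} we apply the results to examples, among them the two test cases of \cite{CG}.

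\section{Conservative solutions and their dispersive approximation}\label{sec:background}

The energy space is
\[
E=\{u\in L^\infty(\R):u'\in L^2(\R)\},\qquad \|u\|_E=\|u\|_\infty+\|u'\|_2 .
\]
Let $\D$ be the set of pairs $(u_0,\mu_0)$, where $u_0\in E$ and $\mu_0$ is a finite positive measure with absolutely continuous part $u_0'^2\,dx$. If only $u_0$ is given, we take $d\mu_0=u_0'^2\,dx$. Weak convergence of finite measures is understood against bounded continuous functions.

\begin{definition}[\cite{BHR}]\label{def:cons}
For $(u_0,\mu_0)\in\D$ let $y_0(\xi)=\sup\{x:x+\mu_0((-\infty,x))<\xi\}$ and
\begin{equation}\label{eq:cons}
y(t,\xi)=y_0(\xi)+tu_0(y_0(\xi))+\frac{t^2}{4}\Big(H(\xi)-\frac12\mu_0(\R)\Big),\qquad H(\xi)=\xi-y_0(\xi).
\end{equation}
The conservative solution $(\bar u,\bar\mu)$ is given by $\bar u(t,y)=y_t$ and $\bar\mu(t)=y(t)_\#(H_\xi\,d\xi)$.
\end{definition}

If $a$ is not an atom of $\mu_0$, we write $\bar y(t,a)$ for the curve \eqref{eq:cons} that starts at $a$, and $\bar U=\bar y_t$. On intervals where $\mu_0$ is absolutely continuous,
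\begin{equation}\label{eq:slope}
\bar y_a=\Big(1+\frac t2u_0'\Big)^2,\qquad \bar u_x(t,\bar y)=\frac{2u_0'}{2+tu_0'}\quad\text{where }u_0'\ne-\frac2t .
\end{equation}
An atom opens into an interval on which $\bar u_x=2/t$. For $d\mu_0=u_0'^2\,dx$ these formulas show that $\|\bar u_x(t)\|_2=\|u_0'\|_2$ for all but countably many $t$, and that $u_0\mapsto\bar u$ is continuous from $E$ to $L^\infty([0,T]\times\R)$. Both \eqref{eq:dHS} and the class of conservative solutions are invariant under
\begin{equation}\label{eq:reverse}
u(t,x)\mapsto u(T-t,-x).
\end{equation}

We call $u_0\in E$ smooth if $u_0'\in H^j(\R)$ for all $j$. The next result is stated in \cite{AA} for $\e=1$ and with the primitive $\frac12\int_{-\infty}^x$. A scaling and a uniformly accelerated frame convert it to \eqref{eq:dHS}.

\begin{theorem}[{\cite[Thm.~1.2 and Lem.~2.3]{AA}}]
For $\e>0$ and smooth $u_0$, problem \eqref{eq:dHS} has a unique global solution with $u\in C([0,T],E)$ and $u_x\in C([0,T],H^j(\R))$ for all $j$ and $T$. It conserves $\|u_x\|_2$.
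\end{theorem}

\begin{lemma}\label{lem:compact}
The smooth solutions with $0<\e\le1$ and $\|u_0\|_E\le R$ are uniformly bounded and uniformly equicontinuous on $[0,T]\times\R$.
\end{lemma}

\begin{proof}
We have $|u(t,x)-u(t,y)|\le R|x-y|^{1/2}$. Let $f$ be the right-hand side of \eqref{eq:dHS} and $\rho$ a mollifier. Then $\tilde u=\rho*u$ satisfies
\begin{equation}\label{eq:moll}
\tilde u_t+\tilde u\tilde u_x=\rho*f-\e\rho''*u_x+\int\rho(x-y)\big(\tilde u(x)-u(y)\big)u_x(y)\,dy .
\end{equation}
The right-hand side is bounded in terms of $R$ and $\rho$. This bounds $\tilde u$, hence $u$ and $\tilde u_t$. Shrinking the support of $\rho$ gives equicontinuity in time.
\end{proof}

For general $u_0\in E$, a \emph{solution} of \eqref{eq:dHS} means a locally uniform limit of smooth solutions, with the same $\e$, whose data tend to $u_0$ in $E$. Solutions exist by Lemma~\ref{lem:compact}, and they include those constructed in \cite{AA}. We never need their uniqueness.

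\begin{definition}\label{def:select}
We write $u_0\in\C_T$ if $u^j\to\bar u$ uniformly on $[0,T]\times\R$ whenever $u^j$ solves \eqref{eq:dHS} with $\e=\e_j\downarrow0$ and $u^j(0)\to u_0$ in $E$.
\end{definition}

It suffices to check this for smooth solutions. Since $\|u^j_x(t)\|_2\le\|u^j_x(0)\|_2$, it implies that $u^j_x(t)\to\bar u_x(t)$ in $L^2(\R)$ for all but countably many $t\le T$.

\section{The limit system}\label{sec:limit}

In this section $u^\e$ is a sequence of smooth solutions on $[0,T]$, with $\e\to0$ and data bounded in $E$. We let $M$ be a bound for $|u^\e|$, denote the right-hand side of \eqref{eq:dHS} by $f^\e$, and put
\[
v^\e=u^\e_x,\qquad h=\sqrt{3\e/2}.
\]
Then
\begin{equation}\label{eq:v}
v^\e_t+(u^\e v^\e)_x+\e v^\e_{xxx}=\tfrac12(v^\e)^2 .
\end{equation}

\subsection{A balance law and a dispersive estimate}

We omit the superscript $\e$ in this subsection. For $z\ge M+1$ let $G(x,y)$ be the kernel of $(z-u-6\e\partial_x^2)^{-1}$. The maximum principle and the equation for $G$ give, with $\omega=\sqrt{z-M}$,
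\begin{equation}\label{eq:Gbound}
0<G(x,y)\le\frac{1}{4h\omega}e^{-\omega|x-y|/(2h)},\qquad |G_y(x,y)|\le\frac{C_z}{h^2}e^{-|x-y|/(2h)} .
\end{equation}
Put $g(x)=8hG(x,x)$ and $w=g_x$. By the resolvent identity, the first and second derivatives of $g$ with respect to $u\in L^\infty(\R)$ are
\begin{align*}
A\phi(x)&=8h\int G(x,y)^2\phi(y)\,dy,\\
B(\phi,\psi)(x)&=16h\iint G(x,y)G(y,y')G(y',x)\phi(y)\psi(y')\,dy\,dy' .
\end{align*}
Since $g$ commutes with translations and depends only on $z-u$,
\begin{equation}\label{eq:transl}
w=Av,\qquad (A\phi)_x=A\phi'+B(\phi,v),\qquad B(1,\psi)=-\partial_zA\psi .
\end{equation}

\begin{lemma}\label{lem:balance}
We have
\begin{equation}\label{eq:balance}
(vw)_t+\big(uvw+\e(vw)_{xx}-3\e v_xw_x\big)_x=\tfrac12\big(vA(v^2)-v^2Av\big)+vB(f,v).
\end{equation}
For $\theta\in C_c^\infty(\R^2)$ it follows that, uniformly in $t$,
\begin{equation}\label{eq:tested}
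\frac{d}{dt}\int\theta vw\,dx=\int\Big(\theta_tvw+\theta_x\big((2z-u)vw-v^2g\big)+\theta vB(f,v)\Big)dx+O(h^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
We first recall two classical identities, cf.\ \cite[Sec.~2]{KV}. A product of two solutions of $6\e\psi''=(z-u)\psi$ is annihilated by $6\e\partial^3-4(z-u)\partial+2v$. This applies to $g$, so that
\begin{equation}\label{eq:gode}
3\e w_{xx}=2(z-u)w-vg .
\end{equation}
It also applies to $W(y)=8hG(x,y)^2$ for $y\neq x$. At $y=x$ the functions $6\e W'$ and $6\e W''$ jump by $-2g(x)$ and $-2w(x)$. Integration by parts therefore gives
\[
A\big(-6\e\phi'''+4(z-u)\phi'-2v\phi\big)=2\phi'g-2\phi w .
\]
Take $\phi=u$ and use $Av=w$ and \eqref{eq:gode}. The result is $A(uv+\e v_{xx})=uw+\e w_{xx}$.

Hence $g_t=Au_t=Af-uw-\e w_{xx}$. As $f_x=\frac12v^2$, \eqref{eq:transl} yields
\[
w_t+(uw)_x+\e w_{xxx}=\tfrac12A(v^2)+B(f,v).
\]
Together with \eqref{eq:v} this proves \eqref{eq:balance}.

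Now multiply \eqref{eq:balance} by $\theta$ and integrate. The flux contributes
\[
\int v\big(\theta_x(uw+3\e w_{xx})+3\e\theta_{xx}w_x+\e\theta_{xxx}w\big)dx .
\]
By \eqref{eq:Gbound} and \eqref{eq:gode}, $w$ and $h^2w_{xx}$ are bounded in $L^2$. So the last two terms are $O(h)$, and \eqref{eq:gode} turns the first into the one in \eqref{eq:tested}. Since $A$ is symmetric, the cubic terms contribute $\frac12\int v^2(A(\theta v)-\theta Av)\,dx$. Finally, $\|A(\theta v)-\theta Av\|_\infty\le Ch^{1/2}\|v\|_2$ by \eqref{eq:Gbound} and the Cauchy--Schwarz inequality.
\end{proof}

To treat the term $B(f,v)$, we need to know that oscillations of wavelength $h$ do not concentrate on intervals of length $h$. Consider the bounded quantity
\[
d_h(t)=h^{-1/2}\sup_{|x-y|\le h}|u(t,x)-u(t,y)| .
\]

\begin{lemma}\label{lem:disp}
We have $\int_0^Td_h\,dt\to0$ as $\e\to0$.
\end{lemma}

\begin{proof}
Fix $N,\Lambda\ge1$ and $t_0$. For $0\le s\le\Lambda$ put $V(s,r)=h^{1/2}v(t_0+hs,hr)$. Then $\|V\|_2=\|v\|_2$ and
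\[
V_s+(uV)_r+\tfrac23V_{rrr}=\tfrac12h^{1/2}V^2 .
\]
If $\Pi_N$ is a smooth even cutoff to frequencies at most $N$, then
\[
d_h=\sup_{|I|\le1}\Big|\int_IV\,dr\Big|\le CN^{-1/2}+\|\Pi_NV\|_\infty ,
\]
where $I$ ranges over intervals. Given $(s_1,r_1)$, let $c=u(t_0,hr_1)$. Let $\psi$ solve $\psi_s+c\psi_r+\frac23\psi_{rrr}=0$, with $\psi(s_1)$ the kernel of $\Pi_N$ centered at $r_1$. The functions $\psi(s,r_1+\cdot)$ are bounded in the Schwartz class. By Lemma~\ref{lem:compact},
\[
\frac{d}{ds}\int\psi V\,dr=\int(u-c)\psi_rV\,dr+\frac12h^{1/2}\int\psi V^2\,dr=o(1),
\]
uniformly in $t_0$, $s_1$ and $r_1$. Hence $\|\Pi_NV(s)\|_\infty\le\|e^{-\frac23s\partial^3}\Pi_NV(0)\|_\infty+o(1)$. We now use the Strichartz estimate $\|e^{-s\partial^3}V_0\|_{L^6_sL^\infty_r}\le C\|V_0\|_2$, see \cite{KPV}. It shows that the mean of $d_h$ over any time interval of length $\Lambda h$ is at most $C(N^{-1/2}+\Lambda^{-1/6})+o(1)$. Let $\e\to0$, and then $N,\Lambda\to\infty$.
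\end{proof}

\subsection{Passage to the limit}

We use the following facts about Wigner measures \cite{Ge,LP}. Let $K(x,r)$ be continuous and compactly supported in $x$, with $\int\sup_x|K|\,dr<\infty$. Put
\[
a(x,k)=\int K(x,r)e^{-ikr}dr,\qquad a(x,hD)v(x)=\int K(x,r)v(x-hr)\,dr .
\]
A bounded real sequence $v^\e$ in $L^2(\R)$ has a subsequence along which $\int v^\e a(x,hD)v^\e dx\to\int a\,dm$ for all such $a$. The Wigner measure $m$ is finite, positive and even in $k$. Its $x$-marginal is at most any weak-$*$ limit of $(v^\e)^2dx$. If $v^\e\rightharpoonup v$, then $m\ge v^2dx\otimes\delta_0$.

\begin{definition}
The data $u^\e(0)$ are admissible if they converge uniformly to some $u_0$, and $v^\e(0)$ has a Wigner measure with bounded support in $k$ and with mass $F_\infty=\lim\|v^\e(0)\|_2^2$.
\end{definition}

Data that converge in $E$ are admissible, with Wigner measure $u_0'^2\,dx\otimes\delta_0$.

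Given a limit $u$ of $u^\e$, we replace $k$ by the variable $q=u(t,x)-k^2$ and regard Wigner measures as measures in $(x,q)$. We write
\[
p=u(t,x)-q=k^2,\qquad \Omega=\{(t,x,q):0\le t\le T,\ p>0\}.
\]

\begin{theorem}\label{thm:limit}
Let the data be admissible. Along a subsequence the following holds.
\begin{enumerate}[label=(\roman*)]
\item $u^\e\to u$ uniformly on $[0,T]\times\R$.
\item For every $t$, the sequence $v^\e(t)$ has a Wigner measure $m(t)$ of mass $F_\infty$, which is weakly continuous in $t$. Moreover, $v^\e(t)^2dx$ converges weakly to the $x$-marginal $\mu(t)$ of $m(t)$.
\item With $F(t,x)=\mu(t,(-\infty,x))$ and $f=\frac12F-\frac14F_\infty$, equation \eqref{eq:sysu} holds.
\item There is a Borel function $\varphi$ with $f(t,x-)\le\varphi(t,x,q)\le f(t,x+)$ such that $n(t)=p^{-1/2}m(t)|_{\{p>0\}}$ satisfies
\begin{equation}\label{eq:vlasov}
n_t+((2q-u)n)_x+(\varphi n)_q=0\quad\text{in }\Omega .
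\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:compact} we may assume that $u^\e\to u$ locally uniformly.

\emph{Step 1: Freezing the potential.} The resolvent identity and the H\"older bound on $u^\e$ show that $G(x,y)$ differs by $O(h^{-1/2}e^{-|x-y|/(4h)})$ from the kernel for the constant potential $u^\e(x)$. The same holds for $\partial_zG$. For a constant potential, $g=2(z-u)^{-1/2}$, and $A$ is the Fourier multiplier with symbol
\[
\Psi_z=\frac{1}{\sqrt{z-u}\,(z-u+k^2)}=\frac{1}{\sqrt{z-u}\,(z-q)} .
\]
Hence $g\to2(z-u)^{-1/2}$ locally uniformly. Also, $\theta A$ and $\theta\partial_zA$ differ from the operators with symbols $\theta\Psi_z$ and $\theta\partial_z\Psi_z$ by $o(1)$ in the operator norm on $L^2$.

\emph{Step 2: Proof of (i)--(iii).} By \eqref{eq:tested}, the functions $t\mapsto\int\theta v^\e w\,dx$ are uniformly Lipschitz. Choose a subsequence along which they converge for all $\theta\in C_c(\R)$ and all rational $z\ge M+1$. The numbers $\int\theta\Psi_z\,dm$ determine $m$, because $(z-u)^{-1/2}$ can be absorbed into $\theta$ and the Stieltjes transform is injective. So $m(t)$ exists for every $t$ and is weak-$*$ continuous.

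Comparison with the constant potential $M$ in \eqref{eq:Gbound} gives
\[
\int|v^\e B(f^\e,v^\e)|\,dx\le\tfrac32(z-M)^{-5/2}\|f^\e\|_\infty\|v^\e\|_2^2 .
\]
Use \eqref{eq:tested} with a cutoff $\theta(x/R)$, and let $\e\to0$ and then $R\to\infty$. We obtain
\[
\Big|\int\Psi_z\,dm(t)-\int\Psi_z\,dm(0)\Big|\le C(z-M)^{-5/2}.
\]
As $z\to\infty$, the function $z^{3/2}\Psi_z$ tends to $1$ boundedly. Thus $m(t)$ has mass $F_\infty$, which is the limit of $\|v^\e(t)\|_2^2$. This proves (ii), and (iii) follows.

Let $x_\e\to\pm\infty$. For each $t$ the measures $v^\e(t)^2dx$ are tight. Hence \eqref{eq:moll} and dominated convergence give $u^\e(t,x_\e)-u^\e(0,x_\e)\to\pm\frac14F_\infty t$, uniformly in $t$. The same argument applies to $u$, and (i) follows.

\emph{Step 3: The force term.} In the $y'$-integral defining $B$, write $v^\e(y')=\partial_{y'}(u^\e(y')-u^\e(x))$ and integrate by parts. By \eqref{eq:Gbound},
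\[
\Big|\int G(y,y')G(y',x)v^\e(y')\,dy'\Big|\le Ch^{-3/2}d_h .
\]
Since $f^\e$ is bounded and monotone, $\|f^\e(\cdot+hr)-f^\e\|_2\le C|hr|^{1/2}$. By \eqref{eq:transl} it follows that
\begin{equation}\label{eq:force}
\|B(f^\e,v^\e)+f^\e\partial_zAv^\e\|_2\le Cd_h .
\end{equation}
Consider the Wigner measures of $v^\e\pm f^\e v^\e$, with $t$ as a parameter. By polarization, along a further subsequence there is a finite signed measure $\tilde m$ such that
\[
\iint f^\e v^\e\,a(t,x,hD)v^\e\,dx\,dt\to\int a\,d\tilde m
\]
for all real symbols that are even in $k$.

Take $a=\theta(t,x)b(k)^2$, with $\theta\ge0$ and $b\in C_c^\infty(\R)$ real and even. We have $\|b(hD)v^\e\|_\infty\le Ch^{-1/2}d_h$ and $\|[b(hD),\theta f^\e]v^\e\|_1\le Ch^{1/2}$. Therefore
\[
\int\theta f^\e v^\e\,b(hD)^2v^\e\,dx=\int\theta f^\e\,(b(hD)v^\e)^2\,dx+O(d_h).
\]
By (ii), $f(t,x_1-)-o(1)\le f^\e\le f(t,x_2+)+o(1)$ on any interval $(x_1,x_2)$. Lemma~\ref{lem:disp} shows that, over this interval, $\tilde m$ lies between $f(t,x_1-)m(t)\,dt$ and $f(t,x_2+)m(t)\,dt$. Letting $x_1,x_2$ run through the rationals, we get $\tilde m=\varphi\,m(t)\,dt$ with $\varphi$ as in (iv).

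We can now pass to the limit in \eqref{eq:tested}, using \eqref{eq:force} and the identity $(2z-u)\Psi_z-2(z-u)^{-1/2}=(2q-u)\Psi_z$. For $t_1<t_2$ this gives
\begin{equation}\label{eq:kinetic}
\Big[\int\theta\Psi_z\,dm(t)\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\big(\theta_t+(2q-u)\theta_x\big)\Psi_z-\varphi\,\theta\,\partial_z\Psi_z\Big)dm(t)\,dt .
\end{equation}

\emph{Step 4: Proof of (iv).} Both sides of \eqref{eq:kinetic} are analytic in $z\in\mathbb C\setminus(-\infty,M]$, so the identity holds there. Let $\phi\in C_c^\infty(\R)$ be real and supported strictly below the minimum of $u$ on $\supp\theta$. For $\lambda\in\supp\phi$ we have $(\lambda+i0-u)^{-1/2}=-i(u-\lambda)^{-1/2}$. The Sokhotski--Plemelj formula gives
\[
\lim_{\beta\downarrow0}\operatorname{Re}\int\phi(\lambda)\Psi_{\lambda+i\beta}\,d\lambda=-\pi\,\phi(q)\,p^{-1/2},
\]
where the right-hand side is zero for $p=0$. The integrals are bounded by $C(1+|q|)^{-1}$. Integrate \eqref{eq:kinetic} against $\phi$, move $\partial_z$ onto $\phi$, and take real parts. We obtain \eqref{eq:vlasov} tested with $\theta(t,x)\phi(q)$. Such products span a dense set of test functions in $\Omega$.
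\end{proof}

\subsection{Characteristics and rays}

From now on $(u,\mu,n)$ is a limit as in Theorem~\ref{thm:limit}. A \emph{characteristic} is a solution of $\dot\eta=u(t,\eta)$. Characteristics exist through every point, in both time directions. The maximum and the minimum of two characteristics are again characteristics. A \emph{ray} is a Lipschitz solution of
\begin{equation}\label{eq:ray}
\dot x=2q-u(t,x),\qquad f(t,x-)\le\dot q\le f(t,x+)
\end{equation}
along which $p>0$. Since $\dot x=u-2p$, a ray can meet a characteristic only by crossing it from right to left. A ray on $(t_-,t_0]$ is \emph{born} at time $t_-$ if $p\to0$ as $t\downarrow t_-$. Let $\Sigma$ be the closure in $\Omega$ of $\bigcup_t\{t\}\times\supp n(t)$.

\begin{lemma}\label{lem:rays}
Every point of $\Sigma$ is the endpoint of a ray in $\Sigma$ that either starts in $\supp n(0)$ or is born. Moreover, $p$ is bounded on $\Sigma$, and \eqref{eq:sysmu} holds with $P(t)$ the $x$-marginal of $p\,m(t)$.
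\end{lemma}

\begin{proof}
Let $(x,q)\in\supp n(t)$ and let $t'<t$ be close to $t$. Take a neighborhood of $(x,q)$ of radius $C(t-t')$, with $C$ large. Suppose that the components of $(2q-u,\varphi)$ lie in intervals $J_1(r)$ and $J_2(r)$ on this neighborhood at time $r$. Consider the rectangles
\[
R(r)=(x,q)-\int_r^tJ_1\times\int_r^tJ_2 .
\]
Test \eqref{eq:vlasov} with a product of two nonincreasing cutoff functions of the distances to the two factors of $R(r)$. This test function does not increase along the vector field, so its integral against $n(r)$ does not increase. As the cutoffs can be arbitrarily narrow, $R(t')$ meets $\supp n(t')$.

Repeat this step until $t=0$ is reached or $p$ drops below a threshold. This produces a polygon with vertices in the supports. Let the starting points tend to a given point of $\Sigma$, the step sizes tend to zero, and the thresholds tend to zero slowly enough. A subsequence of the polygons converges uniformly. The limit solves \eqref{eq:ray}, because $f(t,\cdot-)$ is lower and $f(t,\cdot+)$ is upper semicontinuous. Cutting it at the last zero of $p$, if there is one, proves the first claim.

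Since $|\dot q|\le\frac14F_\infty$, it follows that $p$ is bounded. Now multiply \eqref{eq:kinetic} by $z^{3/2}$ and let $z\to\infty$ to get \eqref{eq:sysmu}.
\end{proof}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For a characteristic $\eta$, put $\chi_\sigma(t,x)=\chi((x-\eta(t))/\sigma)$. The first two parts of the next lemma adapt arguments for the HS equation from \cite{Da,CJ}.

\begin{lemma}\label{lem:char}
Let $\eta\le\tilde\eta$ be characteristics.
\begin{enumerate}[label=(\roman*)]
\item $\ddot\eta=f(t,\eta-)=f(t,\eta+)$ for almost every $t$.
\item If $u_0'\ge-2/\tau$ on $(\eta(0),\tilde\eta(0))$ and $t<\tau$, then $u_x(t)\ge-2/(\tau-t)$ on $(\eta(t),\tilde\eta(t))$.
\item Suppose that a ray on $(t_-,t_0]$ satisfies $x>\eta$, and that $u_x(t)\ge-C$ on $(\eta(t),x(t))$ for these times. Then the ray is not born at time $t_-$.
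\item If $u_0'\ge-2/\tau$ near $\eta(0)$ and $t<\tau$, then
\[
F(0,\eta(0)-)\le F(t,\eta(t)\pm)\le F(0,\eta(0)+)+\liminf_{\sigma\downarrow0}\int_0^t\!\!\int2|\partial_x\chi_\sigma|\,dP\,dr .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x(t)$ be a $C^1$ curve and $\sigma\ne0$. Denote by $u^\sigma$, $f^\sigma$ and $D^\sigma$ the means of $u$, $f$ and $u_x$ between $x(t)$ and $x(t)+\sigma$. By \eqref{eq:sysu},
\begin{equation}\label{eq:mean}
\dot u^\sigma=f^\sigma+(\dot x-u(t,x))D^\sigma-\tfrac\sigma2(D^\sigma)^2 .
\end{equation}
The last term is bounded by $|\int_x^{x+\sigma}u_x^2\,dz|$, so it tends to zero boundedly. Taking $x=\eta$ and $\sigma\to0\pm$ proves (i).

For (iii), let $\sigma\uparrow0$ in \eqref{eq:mean}. This gives $\frac{d}{dt}u(t,x(t))\le f(t,x-)+2Cp$ in the sense of distributions. By \eqref{eq:ray}, $\dot p\le2Cp$, so $p$ cannot start from zero.

For (ii), let $\ell\ge0$ be the distance between two ordered characteristics lying between $\eta$ and $\tilde\eta$. Where $\ell>0$, part (i), $\mu\ge u_x^2\,dx$ and the Cauchy--Schwarz inequality give $\ddot\ell\ge\dot\ell^2/(2\ell)$. Thus $\sqrt\ell$ is convex. Consequently $\sqrt\ell+(\tau-t)\frac{d}{dt}\sqrt\ell$ is nondecreasing for $t<\tau$, and it is nonnegative at $t=0$. Hence
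\begin{equation}\label{eq:ell}
\dot\ell\ge-\frac{2\ell}{\tau-t},\qquad \ell(t)\ge\Big(1-\frac t\tau\Big)^2\ell(0).
\end{equation}
Any two points of $(\eta(t),\tilde\eta(t))$ lie on such a pair, which proves (ii).

In (iv), part (ii) and \eqref{eq:ell} show that $u_x\ge-C$ in a neighborhood of $\eta$ on $[0,t]$. By \eqref{eq:sysmu},
\[
\frac{d}{dt}\int\chi_\sigma\,d\mu=\int|\partial_x\chi_\sigma|\,\big(2\,dP+(\dot\eta-u)\,d\mu\big).
\]
On $(\eta,\eta+\sigma)$ we have $\dot\eta-u\le C\sigma$. So the last term is at most $C\mu(t,(\eta,\eta+\sigma))$, which tends to zero boundedly. This gives the upper bound. For the lower bound, shift the cutoff by $\sigma$ to the left, and use $P\ge0$ and $\dot\eta-u\ge-C\sigma$ on $(\eta-\sigma,\eta)$.
\end{proof}

The next lemma is the uniqueness argument of \cite{BCZ,GH,GLW}. We include it because we only know that $\mu\ge u_x^2\,dx$.

\begin{lemma}\label{lem:unique}
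If $(u_0,\mu(0))\in\D$ and $n(t)=0$ for almost every $t\le t_0$, then $(u,\mu)$ is the conservative solution on $[0,t_0]$.
\end{lemma}

\begin{proof}
We have $F_t+u\mu=0$. Let a subscript $\sigma$ denote mollification in $x$ at scale $\sigma$, and let $Y^\sigma(t,\cdot)$ be the inverse of $x+F_\sigma(t,x)$. Then
\[
Y^\sigma_t=\frac{(u\mu)_\sigma}{1+\mu_\sigma}=\big(u(t,Y^\sigma)+O(\sigma^{1/2})\big)(1-Y^\sigma_\xi).
\]
In the limit, $Y(t,\xi)=\sup\{x:x+F(t,x)<\xi\}$ is Lipschitz and satisfies $Y_t+UY_\xi=U$, where $U=u(t,Y)$. Since $\mu\ge u_x^2\,dx$, the function $U$ is Lipschitz in $\xi$. So $\dot\xi=U(t,\xi)$ has a bi-Lipschitz flow, along which $\dot Y=U$. Thus $Y$ traces a characteristic, and $H=\xi-Y$ is constant. As $F(t,Y-)\le H\le F(t,Y+)$, Lemma~\ref{lem:char}~(i) gives $\ddot Y=\frac12H-\frac14F_\infty$. This is \eqref{eq:cons}.
\end{proof}

\begin{corollary}\label{cor:only}
Let $u$ be a locally uniform limit of solutions of \eqref{eq:dHS} with $\e\to0$ and data tending to $u_0$ in $E$. If $u$ is a weak solution of the HS equation on a time interval $I$, then $\|u_x(t)\|_2=\|u_0'\|_2$ for almost every $t\in I$. If $I=[0,T]$, then $u=\bar u$.
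\end{corollary}

\begin{proof}
By approximation we may assume that the solutions are smooth. Comparing \eqref{eq:sysu} with the HS equation gives $d\mu(t)=u_x^2(t)\,dx$ for almost every $t\in I$. This proves the first claim. Since $m(t)\ge u_x^2\,dx\otimes\delta_0$, it also gives $n(t)=0$, and Lemma~\ref{lem:unique} applies.
\end{proof}

\section{Convergence towards the conservative solution}\label{sec:conv}

By Lemma~\ref{lem:unique} we have to show that no ray is born. We first do so for a short time and on a half-line.

\begin{definition}
A pair $(u_0,\mu_0)$ is tame on an interval $I$ if $\mu_0-u_0'^2\,dx$ is a finite sum of atoms on $I$, and $I$ is a finite union of intervals on each of which $u_0$ is convex or $u_0'$ is bounded from below.
\end{definition}

\begin{lemma}\label{lem:short}
Let $-\infty\le a_*<\infty$. Suppose that $(u_0,\mu(0))$ is tame on $(a_*,\infty)$ and that $n(0)=0$ over this interval. Then there are $t_1>0$ and a characteristic $\Gamma$ from $a_*$ such that no point of $\Sigma$ has $t<t_1$ and $x>\Gamma(t)$. Here $\Gamma\equiv-\infty$ if $a_*=-\infty$. The time $t_1$ depends only on the restriction of $(u_0,\mu(0))$ to $(a_*,\infty)$.
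\end{lemma}

\begin{proof}
Let $a_1<\dots<a_J$ be the left endpoints of those convex pieces on which $u_0'$ is unbounded from below. On the $j$th such piece put
\[
b_j(t)=\sup\{a:u_0'(a)<-2/t\}.
\]
Then $b_j(t)>a_j$, and $b_j(t)$ decreases to $a_j$ as $t\downarrow0$. Choose $t_1$ so small that $(a_j,b_j(t_1)]$ lies in the interior of its piece and contains no atom, and that $u_0'\ge-2/t_1$ on all other pieces. Put
\[
\Gamma_j(t)=\bar y(t,b_j(t)),\qquad \Gamma_j(0)=a_j,\qquad a_{J+1}=\Gamma_{J+1}=\infty .
\]
We show by downward induction on $j$ that, for $t<t_1$, the curve $\Gamma_j$ is a characteristic of $u$ with no point of $\Sigma$ to its right.

Fix $0<t<t_1$. Let $a\in(b_j(t),a_{j+1})$ not be an atom, and let $\eta\le\Gamma_{j+1}$ be a characteristic from $a$. Since $u_0'\ge-2/t$ on $(b_j(t),a_{j+1})$, Lemma~\ref{lem:char}~(ii) gives $u_x(r)\ge-2/(t-r)$ between $\eta$ and $\Gamma_{j+1}$ for $r<t$. Suppose that a point of $\Sigma$ lies to the right of $\eta$ at such a time. Its ray from Lemma~\ref{lem:rays} satisfies $\eta<x\le\Gamma_{j+1}$ at all earlier times. It cannot start in $\supp n(0)$, and by Lemma~\ref{lem:char}~(iii) it is not born. So there is no such point.

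By Lemma~\ref{lem:char}~(iv), $F$ is then constant along $\eta$. Hence $\eta=\bar y(\cdot,a)$ on $[0,t]$ by Lemma~\ref{lem:char}~(i). Letting $a\downarrow b_j(t)$ gives
\begin{equation}\label{eq:front}
u(t,\Gamma_j(t))=\bar U(t,b_j(t)).
\end{equation}
It also shows that no point of $\Sigma$ lies to the right of $\bar y(r,b_j(t))$ for $r<t$. By Lemma~\ref{lem:rays} this remains true for $r=t$.

For $0<t'<t$ we have $-2/t'\le u_0'\le-2/t$ between $b_j(t')$ and $b_j(t)$. By \eqref{eq:slope}, $0\le\bar y_a(t',\cdot)\le(1-t'/t)^2$ there. Therefore
\[
\Gamma_j(t)-\Gamma_j(t')=(t-t')\bar U(t,b_j(t))+O\big((t-t')^2\big),
\]
locally uniformly in $t>0$. Together with \eqref{eq:front}, this shows that $\Gamma_j$ is a characteristic, and completes the induction.

If $a_1=a_*$, take $\Gamma=\Gamma_1$. Otherwise $u_0'\ge-2/t_1$ on $(a_*,a_1)$. The argument above then excludes points of $\Sigma$ to the right of any characteristic $\eta\le\Gamma_1$ that starts at a finite point of $[a_*,a_1)$. This proves the lemma.
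\end{proof}

\begin{theorem}\label{thm:conv}
Let $u_0\in E$ and $T>0$. Suppose that
\begin{equation}\label{eq:CT}
\begin{gathered}
\R\text{ is a finite union of intervals, on each of which}\\
u_0\text{ is convex or }u_0'\ge-2/T .
\end{gathered}
\end{equation}
Then $u_0\in\C_T$. More generally, let $\mu_0-u_0'^2\,dx$ be a finite sum of atoms, and let smooth admissible data have the limit $u_0$ and the Wigner measure $\mu_0\otimes\delta_0$. Then $u^\e\to\bar u$ uniformly on $[0,T]\times\R$, and $u_x^\e(t)^2dx\to\bar\mu(t)$ weakly for every $t\le T$.
\end{theorem}

\begin{proof}
Consider any limit from Theorem~\ref{thm:limit}. By continuity there is a largest $t_0\le T$ such that $n=0$ on $[0,t_0]$. By Lemma~\ref{lem:unique}, the limit is the conservative solution up to $t_0$.

Suppose that $t_0<T$. We claim that $(\bar u,\bar\mu)(t_0)$ is tame on $\R$. This is clear for $t_0=0$, and otherwise it follows from \eqref{eq:slope}. A piece with $u_0'\ge-2/T$ is mapped to one with $\bar u_x\ge-2/(T-t_0)$, and an atom to one with positive slope. A convex piece without atoms splits into at most three intervals. The one with $u_0'<-2/t_0$ now has positive slope. The one with $u_0'=-2/t_0$ has collapsed to a point. The one with $u_0'>-2/t_0$ is still convex.

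Now apply Lemma~\ref{lem:short} with initial time $t_0$ and $a_*=-\infty$. It gives $n=0$ beyond $t_0$, a contradiction. Thus every limit equals $(\bar u,\bar\mu)$ on $[0,T]$, and the whole sequence converges.
\end{proof}

\begin{corollary}\label{cor:generic}
The set $\bigcap_{T>0}\C_T$ is a dense $G_\delta$ subset of $E$. It contains all piecewise convex data.
\end{corollary}

\begin{proof}
Let $O_j$ be the set of $u_0$ having a neighborhood with the following property: for all sufficiently small $\e$, every solution with datum in this neighborhood stays within $1/j$, on $[0,T]\times\R$, of the conservative solution with the same datum. Then $O_j$ is open, and $\C_T=\bigcap_jO_j$ by the continuity of $u_0\mapsto\bar u$.

To see that $\C_T$ is dense, mollify a given datum, so that $|u_0'|\le2/T$ outside a compact interval. Inside that interval replace it by a fine piecewise linear interpolant. The result satisfies \eqref{eq:CT}. Baire's theorem, applied to integer $T$, finishes the proof.
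\end{proof}

\section{Failure of convergence}\label{sec:fail}

\subsection{Amplification of a wave packet}

We now consider profiles that are singular on the left of a point.

\begin{definition}\label{def:front}
Let $\kappa\ge1$ and $\delta=1/(100\kappa)$. A pair $(u_0,\mu_0)\in\D$ has a front of order $\kappa$ at $x_0$ if it is tame on $(x_0,\infty)$ and the following holds on an open interval with right endpoint $x_0$. The measure $\mu_0$ is absolutely continuous, $u_0'<0$, and the breaking time $\tau=-2/u_0'(a)$, as a function of the label $s=\int_a^{x_0}u_0'^2\,dx$, satisfies
\begin{equation}\label{eq:tau}
|\tau(s)-c_0s^\kappa|\le\delta c_0s^\kappa\quad\text{for almost every }s\in(0,s_1),
\end{equation}
with constants $c_0,s_1>0$.
\end{definition}

Write $a(s)$ for the point with label $s$. Given $\nu>0$ and a small $s_0>0$, define $k_0>0$ by
\[
k_0^2=2\big(u_0(a(3s_0))-u_0(x_0)\big)=\int_0^{3s_0}\tau\,ds ,
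\]
so that $k_0^2$ is comparable to $s_0^{\kappa+1}$. Choose $\zeta\in C_c^\infty((a(3s_0),a(2s_0)))$ with $\int\zeta^2dx=\nu k_0$, and consider the wave packet
\begin{equation}\label{eq:packet}
\phi^\e(x)=\sqrt2\,\frac{h}{k_0}\,\zeta(x)\sin\frac{k_0x}{h}.
\end{equation}
As $\e\to0$, we have $\|\phi^\e\|_\infty\to0$ and $\|\phi^\e_x\|_2^2\to\nu k_0$. Add $\phi^\e$ to admissible data with Wigner measure $\mu_0\otimes\delta_0$. The two summands have mutually singular Wigner measures, so the sum is admissible, with Wigner measure
\begin{equation}\label{eq:seed}
\mu_0\otimes\delta_0+\zeta^2dx\otimes\tfrac12(\delta_{k_0}+\delta_{-k_0})
\end{equation}
in the variables $(x,k)$. The energy $\nu k_0$ of the packet vanishes with $s_0$, but its action, the mass of $n(0)$, equals $\nu$.

\begin{lemma}\label{lem:order}
Let $(x_1,q_1)$ and $(x_2,q_2)$ solve \eqref{eq:ray}, with $x_1<x_2$ and $q_1<q_2$ at some time. From then on, $x_1<x_2$ and $q_2-q_1$ is nondecreasing.
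\end{lemma}

\begin{proof}
As long as $x_1<x_2$, we have $\dot q_1\le f(t,x_1+)\le f(t,x_2-)\le\dot q_2$. At a first contact we would have $\dot x_2-\dot x_1=2(q_2-q_1)>0$, which is impossible.
\end{proof}

\begin{prop}\label{prop:amplify}
Let $(u_0,\mu_0)$ have a front of order $\kappa$ at $x_0$. There are $\nu_0,c>0$ and $t_1\in(0,1]$ such that, for $\nu\le\nu_0$ and all small $s_0$, every limit with initial profile $u_0$ and initial Wigner measure \eqref{eq:seed} satisfies
\begin{equation}\label{eq:loss}
\|u_x(t)\|_2^2\le\mu_0(\R)+\nu k_0-c\,\nu\,t^{\frac{\kappa+1}{2\kappa}},\qquad 0\le t\le t_1 .
\end{equation}
The constants depend only on $\kappa$, $c_0$, $s_1$, on upper bounds for $\|u_0\|_\infty$ and $\mu_0(\R)$, and on the restriction of $(u_0,\mu_0)$ to $(x_0,\infty)$.
\end{prop}

\begin{proof}
We use a uniformly accelerated frame in which $x_0=0$, $u_0(0)=0$ and $f=\frac12(F-\mu_0((-\infty,0)))$. This preserves \eqref{eq:ray} and the lemmas above. In terms of the label $s$, the unperturbed conservative solution is
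\[
\bar y(t,s)=-\frac14\int_0^s(\tau-t)^2\,ds',\qquad \bar U(t,s)=\frac12\int_0^s(\tau-t)\,ds' .
\]

\emph{Step 1: A barrier.} Define $S=S(t)\ge s_0$ by $t=\frac34c_0(S^\kappa-s_0^\kappa)$, and put
\[
\gamma_+(t)=\bar y(t,S),\qquad Q_+(t)=-\frac{1-\delta}{2}\int_0^tS\,dr,\qquad p_+(t)=\bar U(t,S)-Q_+(t).
\]
The quantity $\Delta=c_0S^\kappa-t$ lies between $\frac14c_0S^\kappa$ and $c_0S^\kappa$. Also $\int_0^tS\,dr\ge\frac{\kappa}{\kappa+1}tS$. Hence \eqref{eq:tau} gives
\begin{align*}
2p_+&\ge\frac{1-\delta}{\kappa+1}\big(c_0S^{\kappa+1}+\kappa tS\big)-tS\ge\Big(\frac1{\kappa+1}-4\delta\Big)S\Delta,\\
\bar U(t,S)-\dot\gamma_+&=\frac14(\tau(S)-t)^2\dot S\le\frac{(1+4\delta)^2}{3\kappa}S\Delta .
\end{align*}
By the choice of $\delta$,
\begin{equation}\label{eq:barrier}
\dot\gamma_+\ge2Q_+-\bar U(t,S),\qquad p_+\ge\frac{c_0}{20\kappa}S^{\kappa+1}.
\end{equation}

Let $\eta_L$ be a characteristic from $a(s_1/2)$, and let $\Gamma$ be the characteristic from $0$ given by Lemma~\ref{lem:short}. Choose $t_1\le1$ smaller than the time in that lemma, and such that $S(t_1)<s_1/2$. We also require that all solutions of \eqref{eq:ray} starting in $[a(3s_0),0]\times[-k_0^2,0]$ stay at a fixed positive distance from $\eta_L$ up to $t_1$. Since the velocities are bounded, one $t_1$ works for all small $s_0$.

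Let $t\le t_1$, and let $\eta$ be a characteristic from $a(s)$, where $S(t)\le s\le s_1/2$. Near such labels $\tau-t\ge\frac15c_0s_0^\kappa$. Lemma~\ref{lem:char}~(i) and (iv) give $\ddot\eta\ge-s/2$ on $[0,t]$. Therefore
\[
\eta(t)\ge\bar y(t,s),\qquad u(t,\eta(t))\ge\bar U(t,s)\ge\bar U(t,S(t)).
\]
The first inequality, with $s=S(t)$, shows that every point of
\[
\mathcal R=\{(t,x):0\le t\le t_1,\ \eta_L(t)\le x\le\gamma_+(t)\}
\]
lies on such a characteristic $\eta\ge\eta_L$. Using also Lemma~\ref{lem:char}~(ii), we get
\begin{equation}\label{eq:onR}
u\ge\bar U(t,S)=Q_++p_+\quad\text{and}\quad u_x\ge-C(s_0)\qquad\text{on }\mathcal R .
\end{equation}

\emph{Step 2: No other waves reach the packet.} Let $(\gamma,Q)$ solve \eqref{eq:ray} with $\gamma(0)=a(\frac32s_0)$ and $Q(0)=-\frac14k_0^2$. A solution is obtained by mollifying $f$ in $x$ and passing to the limit. Let $t^*\le t_1$ be such that
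\begin{equation}\label{eq:boot}
\gamma<\gamma_+\quad\text{and}\quad Q<Q_+\qquad\text{on }[0,t^*].
\end{equation}
This holds for small $t^*$. We consider $t\le t^*$ in this step and the next.

Put $c_1=\min(\frac14k_0^2,\min p_+)>0$. By \eqref{eq:onR}, $u-Q\ge c_1$ on $\gamma$. So $(\gamma,Q)$ is a ray, and $\gamma<\Gamma$. We claim that
\begin{equation}\label{eq:gap}
u-Q\ge c_1\quad\text{for }\gamma(t)\le x\le\Gamma(t).
\end{equation}
Follow a characteristic $\eta\le\Gamma$ backward from such a point until it meets $\gamma$ or the initial interval $[\gamma(0),0]$. There $u-Q\ge c_1$, since $u_0\ge0$ on that interval. While $\eta>\gamma$, we have $\frac{d}{dt}(u(t,\eta)-Q)\ge f(t,\eta-)-f(t,\gamma+)\ge0$. This proves \eqref{eq:gap}.

Take a point of $\Sigma$ with $x\ge\eta_L(t)$, and its ray from Lemma~\ref{lem:rays}. At earlier times the ray satisfies $\eta_L<x\le\Gamma$. There are two cases.
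\begin{itemize}
\item The ray starts in $\supp n(0)$. Initially $x<\gamma$ and $-k_0^2\le q\le-\frac12k_0^2$. By Lemma~\ref{lem:order}, $x<\gamma$ and $q<Q$ at all times. Then $p\ge p_+$ by \eqref{eq:onR}.
\item The ray is born at time $t_-$. By \eqref{eq:onR} and Lemma~\ref{lem:char}~(iii), $x(t_-)\ge\gamma_+(t_-)$. By \eqref{eq:gap}, $q(t_-)\ge Q(t_-)+c_1$. Lemma~\ref{lem:order} gives $x>\gamma$ and $q\ge Q+c_1$ afterwards, so that
\[
\frac{d}{dt}(x-\gamma)\ge2c_1-\sqrt{F_\infty(x-\gamma)} .
\]
Hence $x-\gamma\ge\min\big(c_1^2/F_\infty,\min_{[0,t^*]}(\gamma_+-\gamma)\big)>0$.
\end{itemize}
Thus $\Sigma_1=\Sigma\cap\{t\le t^*,\ \eta_L\le x\le\gamma\}$ consists of rays of the first kind. It is a compact subset of $\Omega$, at a positive distance from the rest of $\Sigma\cap\{t\le t^*\}$. The restriction $n_1$ of $n$ to $\Sigma_1$ therefore solves \eqref{eq:vlasov} by itself, and $n_1(t)$ has mass $\nu$.

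\emph{Step 3: The packet changes the force only slightly.} By Step 1, the point $(t,\gamma(t))$ lies on a characteristic $\eta\ge\eta_L$ from $a(s)$, with $S(t)\le s\le s_1/2$. We have $\eta\le\gamma$ on $[0,t]$. A ray of $\Sigma_1$ that meets $\eta$ lies to its right before the meeting, and during that time $u(\cdot,\eta)-q$ is nonincreasing. At the meeting point, therefore,
\[
p\le u_0(a(s))+k_0^2\le C_1s^{\kappa+1},
\]
with $C_1$ depending only on $\kappa$ and $c_0$. By compactness, $p\le K^2:=2C_1s^{\kappa+1}$ at all points of $\Sigma$ close enough to $\eta$, and these points belong to $\Sigma_1$.

Testing the equation for $n_1$ with $\chi_\sigma$ gives
\[
\int_0^t\!\!\int|\partial_x\chi_\sigma|\,(2p+\dot\eta-u)\,dn_1\,dr\le\nu .
\]
Here $p\ge c_1$ and $\dot\eta-u=O(\sigma^{1/2})$. Since $P$ is the marginal of $p^{3/2}n$, the last term in Lemma~\ref{lem:char}~(iv) is at most $K\nu$. Taking the initial energy of the packet into account, we obtain
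\begin{equation}\label{eq:fbound}
f(t,\gamma(t)+)\le-\frac s2+\frac\nu2(k_0+K)\le-\frac{1-\delta}{2}s\le\dot Q_+(t).
\end{equation}
The middle inequality holds for $\nu\le\nu_0$, with $\nu_0$ independent of $s_0$, because $k_0+K\le Cs^{(\kappa+1)/2}$ and $\kappa\ge1$.

\emph{Step 4: Conclusion.} On $[0,t^*]$ we have $\dot Q\le\dot Q_+$ by \eqref{eq:fbound}. By \eqref{eq:barrier} and \eqref{eq:onR}, also $\dot\gamma\le2Q_+-\bar U(t,S)\le\dot\gamma_+$. So neither gap in \eqref{eq:boot} decreases, and by continuity we may take $t^*=t_1$. Finally,
\[
\|u_x(t)\|_2^2\le F_\infty-\int p^{1/2}\,dn_1(t)\le\mu_0(\R)+\nu k_0-\nu\sqrt{p_+(t)} .
\]
Now \eqref{eq:loss} follows from \eqref{eq:barrier} and $c_0S^\kappa\ge t$.
\end{proof}

\subsection{The threshold for piecewise analytic data}

We call $u_0\in E$ \emph{piecewise analytic} if $\R$ is a finite union of closed intervals on each of which $u_0$ is real analytic, and $u_0'(x)\to0$ as $|x|\to\infty$.

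\begin{theorem}\label{thm:threshold}
Let $u_0$ be piecewise analytic, and let $T_*\in(0,\infty]$ be given by \eqref{eq:Tstar}. Then $u_0\in\C_T$ if and only if $T\le T_*$.

If $T_*<\infty$, there are $c,t_1>0$ and smooth solutions $u^j$, with $\e_j\to0$ and $u^j(0)\to u_0$ in $E$, that converge uniformly on $[0,T_*+t_1]\times\R$ to a function $u$ with
\begin{equation}\label{eq:loss2}
\|u_x(t)\|_2^2\le\|u_0'\|_2^2-c\,(t-T_*),\qquad T_*\le t\le T_*+t_1 .
\end{equation}
This function is not a weak solution of the HS equation on any open subinterval of $(T_*,T_*+t_1)$.
\end{theorem}

\begin{proof}
Let $T\le T_*$ be finite. Outside a compact interval we have $u_0'\ge-1/T$. Split that interval into finitely many pieces on which $u_0$ is analytic and either convex or strictly concave. On the strictly concave pieces $u_0'\ge-2/T_*$. So \eqref{eq:CT} holds, and $u_0\in\C_T$.

Now let $T_*<\infty$ and use this partition with $T=T_*$. At least one strictly concave piece has slope $-2/T_*$ at its right endpoint. Let $b$ be the largest such endpoint. By analyticity, as $a\uparrow b$,
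\[
-\frac{2}{u_0'(a)}-T_*=(c_0+o(1))\Big(\int_a^bu_0'^2\,dx\Big)^\kappa
\]
for some $c_0>0$ and some integer $\kappa\ge1$. By \eqref{eq:slope}, the left-hand side equals $-2/\bar u_x(T_*,\bar y(T_*,a))$. To the right of $b$, the slope on all pieces other than the convex ones is bounded away from $-2/T_*$. As in the proof of Theorem~\ref{thm:conv}, $(\bar u,\bar\mu)(T_*)$ is therefore tame to the right of $x_0=\bar y(T_*,b)$. Hence it has a front of order $\kappa$ at $x_0$.

The singular part of $\bar\mu(T_*)$ is a finite sum of atoms. Mollify $\bar u(T_*)$ and add a narrow bump of the appropriate energy at each atom. If the widths shrink slowly enough with $\e$, we obtain smooth admissible data $\psi^\e\to\bar u(T_*)$ with Wigner measure $\bar\mu(T_*)\otimes\delta_0$.

Take $\nu=\nu_0$ and $s_0=1/j$ in \eqref{eq:packet}, and solve \eqref{eq:dHS} with the value $\psi^\e+\phi^\e$ at time $T_*$. By Theorem~\ref{thm:limit} and Proposition~\ref{prop:amplify}, we can choose $\e_j\to0$ with two properties. First, $\|\phi^{\e_j}\|_E\to0$. Second, the corresponding solution $u^j(T_*+\cdot)$ is within $1/j$ of a function satisfying \eqref{eq:loss}. The values $u^j(T_*)$ are then admissible, with Wigner measure $\bar\mu(T_*)\otimes\delta_0$. So a subsequence converges uniformly on $[T_*,T_*+t_1]\times\R$. Since $k_0\to0$ and $\frac{\kappa+1}{2\kappa}\le1$, lower semicontinuity gives \eqref{eq:loss2}.

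Next solve backward from $T_*$ to $0$, using \eqref{eq:reverse}. The profile $\bar u(T_*,-x)$ satisfies \eqref{eq:CT} with $T=T_*$. Indeed, by \eqref{eq:slope} each convex piece of $u_0$ gives rise to at most two convex pieces, and $\bar u_x(T_*)\le2/T_*$ on the images of the others. By Theorem~\ref{thm:conv}, $u^j\to\bar u$ uniformly on $[0,T_*]\times\R$. Moreover,
\[
\|u^j_x(0)\|_2^2=\|u_x^j(T_*)\|_2^2\to\bar\mu(T_*,\R)=\|u_0'\|_2^2 .
\]
Hence $u^j(0)\to u_0$ in $E$. By \eqref{eq:loss2} and Corollary~\ref{cor:only}, $u$ does not solve the HS equation on any open subinterval of $(T_*,T_*+t_1)$. In particular $u_0\notin\C_T$ for $T>T_*$.
\end{proof}

\subsection{Fixed initial data}

By superposing infinitely many packets, we can remove the dependence of the data on $\e$.

\begin{theorem}\label{thm:fixed}
There is a dense set of $u_0\in E$ with the following property. For some $c,t_1>0$ and some sequence $\e_j\to0$, let $u^j$ be any solutions of \eqref{eq:dHS} with $\e=\e_j$ and $u^j(0)=u_0$. Then every locally uniform limit point $u$ of $u^j$ satisfies
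\[
\|u_x(t)\|_2^2\le\|u_0'\|_2^2-ct,\qquad 0\le t\le t_1 .
\]
In particular, $u$ is not a weak solution of the HS equation on any interval $[0,T]$.
\end{theorem}

\begin{proof}
Consider data that are Lipschitz away from $0$ and equal $\lambda_0+\lambda|x|^{2/3}$ near $0$, with $\lambda>0$. They are dense in $E$. Let $w_0$ be one of them. It has a front of order $1$ at $0$, with $\tau=c_0s$ on an interval $I=(-r,0)$.

Let $\mathcal K$ be the set of $w\in E$ with $w(0)=w_0(0)$, $w'=w_0'$ outside $I$, and $|w'-w_0'|\le\frac\delta4|w_0'|$ on $I$. For these functions, $\tau/(c_0s)$ lies between $(1+\frac\delta4)^{-3}$ and $(1-\frac\delta4)^{-3}$. So \eqref{eq:tau} holds, and Proposition~\ref{prop:amplify} applies to all $w\in\mathcal K$ with the same constants.

The interval carrying the packet has length comparable to $s_0^3$, and $|w_0'|$ is comparable to $1/s_0$ on it. Since $k_0$ is comparable to $s_0$, we can take $|\zeta|\le C\sqrt\nu/s_0$. Hence we can fix $\nu\le\nu_0$ such that $|\phi^\e_x|\le\frac\delta4|w_0'|$ whenever $\e$ is small enough, depending on $s_0$.

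Let $d$ be a metric for locally uniform convergence on $[0,t_1]\times\R$. Suppose that $w_{j-1}\in\mathcal K$ agrees with $w_0$ near $0$. Let $Z_j$ be the set of continuous functions with
\[
\|u_x(t)\|_2^2\le\|w_{j-1}'\|_2^2+\frac1j-c\nu t\quad\text{for }0\le t\le t_1 .
\]
Choose $s_0$ so small that $\nu k_0\le1/j$ and that the packet is supported where $w_{j-1}=w_0$. As $\e\to0$, all limit points of solutions with data $w_{j-1}+\phi^\e$ belong to $Z_j$. This follows from Proposition~\ref{prop:amplify}, after approximating by smooth solutions. So there is $\e_j<1/j$ such that $w_j=w_{j-1}+\phi^{\e_j}$ belongs to $\mathcal K$, and every solution with parameter $\e_j$ and datum $w_j$ satisfies $d(u,Z_j)\le1/j$.

For fixed $\e_j$, any sequence of solutions whose data tend to $w_j$ has a subsequence that converges to a solution with datum $w_j$, by Lemma~\ref{lem:compact}. Hence there is $r_j>0$ such that $d(u,Z_j)\le2/j$ for every solution with parameter $\e_j$ and datum within $r_j$ of $w_j$.

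At each stage $\|\phi^{\e_j}\|_E$ can be made as small as we wish. We may therefore arrange that $w_j$ converges in $E$ to some $u_0$, arbitrarily close to $w_0$, with $\|u_0-w_j\|_E\le r_j$ for all $j\ge1$. Then $d(u^j,Z_j)\le2/j$, and the estimate follows by lower semicontinuity. The last claim follows from Corollary~\ref{cor:only}.
\end{proof}

\section{Examples}\label{sec:examples}

The substitution $u(t,x)\mapsto-u(t,-x)$ reverses the sign of $\e$ in \eqref{eq:dHS}. It exchanges convex and concave pieces, so all of our results have counterparts for negative dispersion.

\begin{example}[Multipeakon data]
Let $u_0\in E$ be piecewise linear with finitely many nodes, such as a single decreasing ramp or the datum of \cite[Ex.~5.1]{CG}. It is both piecewise convex and piecewise concave. For either sign of the dispersion, the zero-dispersion limit exists for all times and is the conservative solution.
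\end{example}

\begin{example}[Cusp data]
The datum $u_0=\min(|x|^{2/3},1)$ of \cite[Ex.~5.2]{CG} has a front of order $1$ at the origin. Proposition~\ref{prop:amplify}, with the choice of $s_0$ and $\e_j$ made in the proof of Theorem~\ref{thm:threshold}, shows that it belongs to no $\C_T$. The datum $-u_0$ also breaks continuously during the time interval $[0,3]$. It is piecewise convex, and so it belongs to every $\C_T$.
\end{example}

\begin{example}[Analytic data]
Let $u_0\in E$ be real analytic, with $u_0'\to0$ at infinity and $\min u_0'<0$. Then $u_0''<0$ just to the left of a minimum point of $u_0'$, so $T_*=-2/\min u_0'$. Thus $u_0\in\C_T$ precisely when $T$ does not exceed the first breaking time.
\end{example}

\end{document}
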